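\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\Roman{section}.\arabic{equation}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\lra}[1]{\left\langle #1\right\rangle}

\title{Lattice Parafermions, Conformal Covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the scaling limit of the parafermion two-point function in the
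$\Z_N$ spin model of Fateev and Zamolodchikov, on the square lattice and for
every $N\ge3$. The limit is a non-zero multiple of $z^{-2+2/N}$, as predicted
by parafermionic conformal field theory. This establishes an exact critical
exponent, with rotation covariance and holomorphy of the two-point function,
for an infinite family of interacting models. The first of them is the
three-state Potts model. Lattice parafermions are known to satisfy one half of
the Cauchy--Riemann equations. We show that reflection positivity supplies the
other half at large distances. Positivity for two mirrors at an angle of
$\pi/4$ gives an upper bound on the correlation. The twisted commutation
relation of parafermions gives a lower bound, and the two bounds meet.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that the parafermion in the $\Z_N$ spin model of Fateev and
Zamolodchikov \cite{FZ82} has, at large distances, the two-point function of a
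primary field with conformal weights $(1-\frac1N,0)$. The lattice parafermion
is a one-form, which lives on oriented edges. In the notation of
\S\ref{sec:model}, the correlation between the edge from $z$ to $z+u$ and the
edge from $0$ to $v$ is
\[
 G([z,z+u],[0,v])=-(A+o(1))\,\frac{uv}{z^{\,2-2/N}}\;,
 \qquad A>0\;,\quad |z|\to\infty\;.
\]
This holds for all $N\ge3$, uniformly in the direction of $z$; see
Theorem~\ref{thm:main}.

Our starting point is the work of Jaffe and Liu \cite{JL17}. They study two
reflections of the parafermion algebra, the adjoint and a twisted horizontal
reflection. They relate the two by a quarter turn, the string Fourier
transform. They also note that their braid is a limit of the
Fateev--Zamolodchikov weights. We apply this geometry to the critical model
itself, and we find that it fixes the scaling dimension.

\subsection{Parafermions and Conformal Field Theory}
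Fradkin and Kadanoff defined lattice parafermions as products of a spin and a
disorder variable \cite{FK80}. Zamolodchikov and Fateev constructed a
conformal field theory of central charge $2(N-1)/(N+2)$, generated by a chiral
parafermion of weight $1-\frac1N$. They proposed that it describes their
lattice model \cite{ZF85}. Corner transfer matrices, numerical work and the
Bethe ansatz all support this proposal \cite{JMO86,Alc87,Alb92}.

The case $N=2$ is the Ising model, where the fermion is free and the
convergence is known \cite{Smi10,HS13}. The cases $N=3,4$ are the three-state
Potts model and a critical Ashkin--Teller model. They are related to
random-cluster and six-vertex models, for which one has powerful rigorous
methods \cite{DST17,DKLM26}. For $N\ge5$ the predicted central charge exceeds
one, and those methods do not apply. In this range we know of no earlier proof
of the value of any critical exponent.

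\subsection{The Missing Cauchy--Riemann Equations}
Rajabpour and Cardy found that, at the Fateev--Zamolodchikov point, the contour
sum of the parafermion around each elementary rhombus vanishes \cite{RC07}.
This gives one equation for every two unknowns. So it does not determine the
correlation functions, nor does it imply that their limits are holomorphic. The
same difficulty is the standard obstacle to extending Smirnov's method beyond
the Ising model; see \cite{DS12}. In Corollary~\ref{cor:CR} we show that the
missing equations hold asymptotically, in the norm defined by reflection
positivity.

\subsection{Reflection Positivity}
The conservation law makes the parafermion the gradient of a potential. A
quarter turn multiplies the two-point function $K$ of this potential by
$e^{\pi i/N}$. We prove that $K(z)\sim Cz^{2/N}$ in three steps.

\begin{itemize}
\item In \S\ref{sec:RP} we obtain two spectral representations of $K$, one for
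a mirror along an axis and one for a mirror along a diagonal. The positivity
is of the twisted kind studied in \cite{JP15,JJ17,JL17}.

\item In \S\ref{sec:upper} we compare the two representations by means of an
elementary convexity inequality. This shows that $K$ grows with exponent at
most $2/N$. It also shows that growth at this rate can only come from the light
cone, where the energy equals the modulus of the momentum.

\item In \S\ref{sec:lower} we consider parafermions on the mirror. The adjoint
makes their correlation positive definite, while the twisted reflection fixes
its phase. So its generating function takes values in a sector of opening
$\pi(1-\frac2N)$. Herglotz's theorem then gives the matching lower bound.
\end{itemize}

Diagonal reflections are a classical tool \cite{MM77,FILS78}. The idea that
positivity, conservation and rotation invariance together produce a chiral
current goes back to Zamolodchikov's work in the continuum \cite{Zam86}. On the
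lattice the closest earlier work is that of Duminil-Copin, Kozlowski, Lammers
and Manolescu \cite{DKLM26}. They combine a spectral representation with a
separate theorem on rotation invariance, in order to identify the limit of the
six-vertex height function. Here rotation covariance is a conclusion. We use
neither the Yang--Baxter equation nor the Bethe ansatz.

\subsection{Scope}
Our theorem concerns the two-point function in the whole plane. We do not prove
convergence of the higher correlation functions, or conformal invariance in
domains with boundary. We do not compute $A$. For the spin itself we obtain
only a power-law lower bound, in Corollary~\ref{cor:spin}.

\section{Lattice Parafermions}\label{sec:model}

\subsection{The model}
Throughout the paper
\[
 N\ge3\;,\qquad q=e^{2\pi i/N}\;,\qquad \alpha=\frac2N\;.
\]
The sites are the points of $\LL=\Z+i\Z$, and the edges are the unit segments
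between them. We identify a face with its center. Define the weights by
$W(0)=1$ and
\begin{equation}\label{eq:W}
 \frac{W(n+1)}{W(n)}
 =\frac{\sin\frac{(4n+1)\pi}{4N}}{\sin\frac{(4n+3)\pi}{4N}}\;,
 \qquad 0\le n\le N-1\;.
\end{equation}
The numerator at $n$ equals the denominator at $N-1-n$. Hence $W$ is a
positive, even function on $\Z_N$. On a finite subgraph with free boundary
conditions, a configuration $(s_x)$ with $s_x\in\Z_N$ has the weight
$\prod W(s_y-s_x)$, the product being over edges. Let $\mathcal Z$ denote the
partition function, and put $\sigma_x=q^{s_x}$.

\begin{proposition}\label{prop:ferro}
All Fourier coefficients of $W$ are positive. As the subgraph increases to
$\LL$, the expectations of local functions converge. The limit $\lra{\,\cdot\,}$
does not depend on the exhaustion.
\end{proposition}

\begin{proof}
See Appendix A.
\end{proof}

\subsection{Twisted spins}
We describe disorder variables in a way that needs no choice of branch cuts.

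\begin{definition}
Let $a,a'$ be faces. Let $\varphi(z)$ be one of the multivalued angles
$\arg(z-a)$ or $\arg(z-a)-\arg(z-a')$. A \emph{$\varphi$-twisted configuration}
is a choice of an $N$th root $\tau_x$ of $e^{i\varphi(x)}$ at each site. If
$\delta\varphi$ is the increment of $\varphi$ along the edge from $x$ to $y$,
define $n_{xy}\in\Z_N$ by
\[
 \tau_y=q^{n_{xy}}\,e^{i\delta\varphi/N}\,\tau_x\;.
\]
The weight of the configuration is $\prod W(n_{xy})$.
\end{definition}

A \emph{corner} is a pair $e=(x,a)$, where $x$ is a vertex of the face $a$. For
corners $e=(x,a)$ and $e'=(x',a')$, take $\varphi=\arg(z-a)-\arg(z-a')$ and put
\[
 H(e,e')=\lim\ \frac1{\mathcal Z}\sum_\tau\tau_x\,\overline{\tau_{x'}}\,
 \prod W(n)\;.
\]

\begin{lemma}\label{lem:H}
The limit exists, and $|H(e,e')|\le\lra{\sigma_x\overline{\sigma_{x'}}}\le1$.
Lattice translations and rotations preserve $H$. Lattice reflections replace
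$H$ by its complex conjugate.
\end{lemma}

\begin{proof}
Choose a branch of $\varphi$ that is continuous off a dual path from $a'$ to
$a$, and write $\tau=\sigma e^{i\varphi/N}$. Then $n_{xy}=s_y-s_x$, except on
the edges crossing the path, where there is a shift by $\pm1$. So we are taking
the expectation of a local function, and Proposition~\ref{prop:ferro} applies.
Expand each $W$ in its Fourier series. This gives the same sum over
$\Z_N$-valued flows as for $\lra{\sigma_x\overline{\sigma_{x'}}}$, with a phase
attached to each positive term. The bound follows.

Translations and rotations preserve $\varphi$. A reflection changes its sign.
One compensates by conjugating $\tau$, which preserves the weights as $W$ is
even.
\end{proof}

\subsection{The two-point function}
Suppose that $e$ and $e'$ are far apart, and let $\theta$ be a determination of
$\arg(x-x')$. Define
\begin{equation}\label{eq:G}
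 G(e,e')=H(e,e')\,
 \exp\Big(\frac iN\big(\arg(x-a')+\arg(a-x')\big)\Big)\;,
\end{equation}
with both arguments close to $\theta$. The last factor removes the phases that
each twist induces at the distant spin. What remains is the usual correlation
of two parafermions of opposite charge. Each is a spin times a disorder
variable times the $N$th root of the direction of its corner.

The function $G$ is multivalued. By Lemma~\ref{lem:H},
\begin{equation}\label{eq:Gsym}
 \begin{array}{ll}
 \theta\mapsto\theta+2\pi & \text{multiplies $G$ by $q^2$,}\\
 \text{a quarter turn, with }\theta\mapsto\theta+\frac\pi2,
   & \text{multiplies $G$ by $e^{\pi i/N}$,}\\
 z\mapsto\bar z,\text{ with }\theta\mapsto-\theta,
   & \text{conjugates $G$.}
 \end{array}
\end{equation}
For two vertices $x,y$ of a face $a$, we use the formal difference
\[
 [x,y]=(x,a)-(y,a)\;,
\]
and we extend $G$ bilinearly. We shall see that for an edge the choice of the
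adjacent face does not matter. Taking a difference is essential. A single
corner is expected to contain a field of lower dimension than the chiral
parafermion; see \cite{MCALF14} for $N=3$.

\begin{theorem}[\bf Conformal Covariance]\label{thm:main}
For each $N\ge3$ there is a constant $A>0$ such that, for
$u,v\in\{\pm1,\pm i\}$,
\[
 G([z,z+u],[0,v])=-(A+o(1))\,uv\,z^{-2+2/N}
\]
as $|z|\to\infty$ in $\LL$. The power is defined by $\arg z=\theta$, and the
convergence is uniform in $\theta$.
\end{theorem}

The proof occupies the rest of the paper.

\section{Reflection Positivity}\label{sec:RP}

\subsection{The twisted inner product}
We work in two \emph{frames}, the axial frame $\vartheta=0$ and the diagonal
frame $\vartheta=\pi/4$. In the frame $\vartheta$ we rotate coordinates by
$-\vartheta$, and we call the new real axis $\ell$ the \emph{mirror}. Write
$z=z_1+iz_2$ and $z^*=-\bar z$. Let $\HH$ be the closed upper half-plane, and
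let $\Lambda$ be the semigroup of sites in $\HH$. The sites on $\ell$ have
spacing $d=1$ or $d=\sqrt2$. Put $t=id\in\Lambda$. A corner $(x,a)$ lies in
$\HH$ if $x,a\in\HH$. Inner products are anti-linear in the first variable.

\begin{proposition}[\bf Twisted Reflection Positivity]\label{prop:RP}
In each frame there is a Hilbert space spanned by vectors $\Psi_e$, indexed by
the corners in $\HH$, with the following property. If $e=(x,a)$ and the mirror
image $\overline{e'}$ of $e'=(x',a')$ lie in $\HH$, then
\begin{equation}\label{eq:inner}
 \lra{\Psi_{\overline{e'}},\Psi_e}
 =H(e,e')\exp\Big(\frac iN\big(\arg(x-a')+\arg(x'-a)\big)\Big)\;,
\end{equation}
where $\arg(x-a')\in[0,\pi]$ and $\arg(x'-a)\in[-\pi,0]$. For $w\in\Lambda$,
the maps $T_w\Psi_e=\Psi_{e+w}$ define commuting contractions. They satisfy
$T_w^*=T_{w^*}$ and $T_t\ge0$.
\end{proposition}

\begin{proof}
Take a large box that is symmetric about $\ell$, and let $s$ denote the spins
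on $\ell$. Consider the configurations $\tau^+$ on the upper half of the box
that are twisted by $\arg(z-a)$, and that satisfy
\[
 \tau^+_y=q^{s_y}e^{i\arg(y-a)/N}\;,\qquad \arg(y-a)\in[-\pi,0]\;,
 \qquad\text{for }y\in\ell\;.
\]
Let $\Psi_e(s)$ be the sum of $\tau^+_x\prod W(n)$ over these configurations.
The product is over the edges in $\HH$ that are not contained in $\ell$. Give
$s$ the positive weight $\mathcal Z^{-1}\prod W(s_y-s_x)$, where this product
is over the edges in $\ell$.

Reflect a configuration contributing to $\Psi_{\overline{e'}}(s)$, without
conjugating it. We obtain a configuration $\tau^-$ on the lower half that is
twisted by $-\arg(z-a')$. Define
\[
 \tau_z=\begin{cases}
 \tau^+_z\,e^{-i\arg(z-a')/N}\;,& z_2\ge0\;,\quad \arg(z-a')\in[0,\pi]\;,\\
 \tau^-_z\,e^{i\arg(z-a)/N}\;,& z_2\le0\;,\quad \arg(z-a)\in[-\pi,0]\;.
 \end{cases}
\]
The two formulas agree on $\ell$. They give a weight-preserving bijection from
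the triples $(s,\tau^+,\tau^-)$ onto the configurations that define $H(e,e')$.
Comparing $\tau^+_x\overline{\tau^-_{x'}}$ with $\tau_x\overline{\tau_{x'}}$
gives \eqref{eq:inner} in the box. The limit of these Gram matrices defines the
Hilbert space.

The right side of \eqref{eq:inner} is translation invariant, which gives the
formula for $T_w^*$. It is also bounded. So the usual iteration of the Schwarz
inequality shows that $T_w$ is a well-defined contraction.

In the diagonal frame $t=w+w^*$ with $w=e^{\pi i/4}$, so $T_t\ge0$. In the
axial frame, repeat the construction in a box symmetric about the line
$z_2=\frac12$. The two halves are now coupled by the kernel
$\prod_yW(s_y-s'_y)$. This kernel is positive definite by
Proposition~\ref{prop:ferro}, so again $T_t\ge0$.
\end{proof}

For distant corners, and with $\theta\in[\vartheta,\vartheta+\pi]$,
equation \eqref{eq:inner} reads
\begin{equation}\label{eq:innerG}
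 \lra{\Psi_{\overline{e'}},\Psi_e}=e^{-i\alpha(\vartheta+\pi/2)}\,G(e,e')\;.
\end{equation}

\subsection{The conservation law}
The next identity is due to Rajabpour and Cardy \cite{RC07}. We prove it in our
conventions.

\begin{proposition}\label{prop:cons}
Suppose that both faces $a,b$ adjacent to the edge $xy$ lie in $\HH$. Then
\[
 \Psi_{(x,a)}-\Psi_{(y,a)}=\Psi_{(x,b)}-\Psi_{(y,b)}\;.
\]
\end{proposition}

\begin{proof}
Let $\omega(z)\in(-\pi,\pi)$ be the argument of $(z-b)/(z-a)$, defined off the
segment from $a$ to $b$. The map $\tau\mapsto\tau'=\tau e^{i\omega/N}$ takes
configurations twisted at $a$ to configurations twisted at $b$. It preserves
$s$, and it preserves $n$ on every edge other than $xy$.

Name the faces so that $b$ is on the left of the edge from $x$ to $y$, and put
$\zeta=e^{\pi i/2N}$. Along this edge the angles about $a$ and $b$ change by
$-\pi/2$ and $\pi/2$. Also $\omega(x)=\pi/2$ and $\omega(y)=-\pi/2$. So if
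$\tau'$ has edge variable $n$, then $\tau$ has edge variable $n+1$, and
\[
 \tau_x-\tau_y=\tau_x\,(1-q^n\zeta^3)\;,\qquad
 \tau'_x-\tau'_y=\tau_x\,\zeta\,(1-q^n\zeta)\;.
\]
Equation \eqref{eq:W} says that
$(1-q^n\zeta^3)\,W(n+1)=\zeta\,(1-q^n\zeta)\,W(n)$. Hence the identity holds
term by term.
\end{proof}

The rhombi $xayb$ contained in $\HH$ form a simply connected complex. So there
are vectors $\Phi$, indexed by the sites and faces in $\HH$, with $\Phi(0)=0$
and $\Phi(a)-\Phi(x)=\Psi_{(x,a)}$. The difference $[x,y]$ corresponds to
$\Phi(y)-\Phi(x)$, and
\begin{equation}\label{eq:cocycle}
 \Phi(z+w)=\Phi(w)+T_w\Phi(z)\;,\qquad z,w\in\Lambda\;.
\end{equation}

\subsection{The potential}
In this subsection we return to the original coordinates.

\begin{proposition}\label{prop:K}
There is a function $K(z)$, defined for large $z\in\LL$ together with a
determination of $\arg z$, such that for distant edges
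\begin{equation}\label{eq:GK}
 G([x,y],[x',y'])=-K(y-y')+K(x-y')+K(y-x')-K(x-x')\;.
\end{equation}
It satisfies $K(e^{\pi i/2}z)=e^{\pi i/N}K(z)$ and $K(\bar z)=\overline{K(z)}$.
\end{proposition}

\begin{proof}
Two distant edges are separated by a lattice row or column. By
\eqref{eq:innerG} and Proposition~\ref{prop:cons}, their correlation does not
depend on the choice of adjacent faces. The sum of $[x,y]$ around a face
vanishes if one uses that face for all four edges. So $G$ is a closed one-form
in each variable.

Consider a closed one-form on the universal cover of the exterior of a box.
Suppose that the deck transformation multiplies it by $q^2$. As $q^2\ne1$, it
has exactly one primitive with the same property. Apply this to the first
variable of $G$. By uniqueness the result is a closed one-form in the second
variable, and we apply it again. Uniqueness also shows that the double
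primitive is translation invariant, and that it inherits the symmetries
\eqref{eq:Gsym}.
\end{proof}

On each ray $\arg z=\theta\in\frac\pi4\Z$, these symmetries make
$e^{-i\alpha\theta}K(z)$ real. As a function of $r=|z|$, it depends only on
whether the ray is axial or diagonal.

Fix a frame. Let $b(r)$ be this real function for the direction of $\ell$, and
let $\tilde b(r)$ be the other one. In general a tilde refers to the other
frame. Put
\[
 k(z)=e^{-i\alpha(\vartheta+\pi/2)}K(e^{i\vartheta}z)\;,
 \qquad 0\le\arg z\le\pi\;.
\]
At distant sites we have $k(z^*)=\overline{k(z)}$ and
\begin{equation}\label{eq:rays}
 k(ir)=b(r)\;,\qquad
 k(r)=e^{-\pi i/N}b(r)\;,\qquad
 k(re^{\pi i/4})=e^{-\pi i/2N}\,\tilde b(r)\;.
\end{equation}
Write $\Delta_uk(z)=k(z+u)-k(z)$. For fixed $u,v\in\Lambda$ and large
$z\in\Lambda$, equations \eqref{eq:innerG} and \eqref{eq:GK} give
\begin{equation}\label{eq:second}
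 \lra{\Phi(v^*),T_z\Phi(u)}=-\Delta_u\Delta_vk(z)\;.
\end{equation}

\subsection{The spectral representation}
The joint spectrum of the $T_w$ consists of characters $\chi$ of $\Lambda$ with
$|\chi|\le1$, $\chi(z^*)=\overline{\chi(z)}$ and $\chi(t)\ge0$.

\begin{proposition}\label{prop:spec}
In each frame there is a positive measure $\mu$ on the non-trivial characters,
finite outside every neighborhood of the trivial one, such that
\begin{equation}\label{eq:spec}
 \lra{\Phi(v^*),T_z\Phi(u)}=\int(1-\chi(u))(1-\chi(v))\,\chi(z)\,d\mu
\end{equation}
for all $u,v,z\in\Lambda$. The function $R(z)=\int(1-\re\chi(z))\,d\mu$ is
finite. There is $\beta\ge0$ such that, for large $z\in\Lambda$,
\begin{equation}\label{eq:Rek}
 \re k(z)=\beta z_2+R(z)+\mathrm{const}\;.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:cocycle}, $(1-T_w)\Phi(z)=(1-T_z)\Phi(w)$. Divide the spectral
measure of $\Phi(w)$ by $|1-\chi(w)|^2$ on the set where $\chi(w)\ne1$. These
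measures agree on overlaps, and they define $\mu$. The finiteness assertion
holds since $\Lambda$ is finitely generated. We obtain \eqref{eq:spec} with the
extra term $\lra{\Phi_0(v^*),\Phi_0(u)}$. Here $\Phi_0$ is the projection of
$\Phi$ onto the invariant vectors, and it is additive.

Put $c_m=\lra{\Phi(d),T_{md}\Phi(d)}$ and $V(m)=\|\Phi(md)\|^2$. Then
\begin{equation}\label{eq:V}
 V(m+1)-V(m)=c_0+2\re\,(c_1+\dots+c_m)\;.
\end{equation}
For large $m$, equations \eqref{eq:rays} and \eqref{eq:second} give
\begin{equation}\label{eq:cg}
 c_m=-e^{-\pi i/N}g_m\;,\qquad
 g_m=2b(md)-b((m+1)d)-b((m-1)d)\;.
\end{equation}
The same equations, applied along the imaginary axis, give
\[
 g_m=\|\Phi_0(t)\|^2+\int(1-\chi(t))^2\chi(t)^{m-1}\,d\mu\ \ge0\;.
\]
Since $V\ge0$ and $\cos\frac\pi N>0$, we infer from \eqref{eq:V} that
$\sum g_m<\infty$ and $V(m)=O(m)$. Hence $\Phi_0(t)=\Phi_0(d)=0$, so
$\Phi_0=0$. Also $\int(1-\chi(t))\,d\mu<\infty$. Now $R$ is finite, because
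\[
 2(1-\re\chi(z))=|1-\chi(z)|^2+1-\chi(z+z^*)\;,
\]
and $z+z^*$ is a multiple of $t$.

By \eqref{eq:second} and \eqref{eq:spec}, the second differences of $\re k-R$
vanish for large $z$. So this function is affine there. It is even in $z_1$,
which gives \eqref{eq:Rek}. Finally $b(r)=\beta r+o(r)$, while
$\cos\frac\pi N\,b(r)=R(r)+\mathrm{const}$ is bounded below. Therefore
$\beta\ge0$.
\end{proof}

For real $r>0$, define the increasing, concave function
\[
 B(r)=\beta r+\int\big(1-\chi(t)^{r/d}\big)\,d\mu\;.
\]
Put $c=\cos\frac\pi{2N}$. For $r\in d\N$, equations \eqref{eq:rays} and
\eqref{eq:Rek} say that $b(r)=B(r)+O(1)$, and that
\begin{equation}\label{eq:AB}
 R(r)=\cos\tfrac\pi N\,B(r)+O(1)\;,\qquad
 \beta r+R(r+ir)=c\,\tilde B(\sqrt2\,r)+O(1)\;.
\end{equation}

\section{The Upper Bound}\label{sec:upper}

\subsection{Sublinear growth}

\begin{lemma}\label{lem:sub}
There is $\gamma_0\in(0,1)$ such that $B(r)=O(r^{\gamma_0})$ in both frames. In
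particular $\beta=0$.
\end{lemma}

\begin{proof}
For $r\in d\N$ we have $\chi(ir)\in[0,1]$, and
\[
 1-\re\chi(r+ir)=(1-\chi(ir))+(1-\re\chi(r))-(1-\chi(ir))(1-\re\chi(r))\;.
\]
Integrate this, and use \eqref{eq:AB} with $1+\cos\frac\pi N=2c^2$. We find
\begin{equation}\label{eq:X}
 c\,\tilde B(\sqrt2\,r)=2c^2B(r)-X(r)+O(1)\;,
\end{equation}
where $X(r)\ge0$ is the integral of the last product. Note that
$\int(1-\chi(ir))^2d\mu=2B(r)-B(2r)$. So the Schwarz inequality gives
\[
 X(r)^2\le2R(r)\,\big(2B(r)-B(2r)\big)\;.
\]

By \eqref{eq:X}, if $B$ is bounded in one frame then it is bounded in both. So
we may assume that both functions tend to infinity. Let $B_n=B(2^{n/2})$, taken
in the axial frame for even $n$ and in the diagonal frame for odd $n$. Put
$\varepsilon_n=2-B_{n+2}/B_n\in[0,1]$. Then
\[
 2c-\frac{\sqrt{2\varepsilon_n}}{c}-o(1)\ \le\ \frac{B_{n+1}}{B_n}\ \le\ 2c+o(1)\;.
\]
As $c\ge\sqrt3/2$, the left side exceeds $3/2$ if $\varepsilon_n\le1/50$ and
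$n$ is large. But $B_{n+2}\le2B_n$. So for large $n$, one of $\varepsilon_n$
and $\varepsilon_{n+1}$ exceeds $1/50$, and
\[
 B_{n+2}B_{n+3}\le\big(4-\tfrac1{25}\big)B_nB_{n+1}\;.
\]
Since $B_n\le B_{n+2}=O(B_{n+1})$, the lemma follows with
$\gamma_0=\frac12\log_2(4-\frac1{25})$.
\end{proof}

A character close to the trivial one has the form
\[
 \chi(z)=e^{-Ez_2+iPz_1}\;,
\]
with energy $E\ge0$ and real momentum $P$. Put $\lambda=E+iP$, and let $U$ be
the set of these characters with $0<|\lambda|\le1$. The complement of $U$ has
finite measure. For $L\ge1$ we claim that
\begin{equation}\label{eq:tail}
 \mu\big(U\cap\{|\lambda|>1/L\}\big)
 +\int_{|\lambda|\le1/L}(LE+L^2P^2)\,d\mu=O(1+B(L))\;.
\end{equation}
The definition of $B$ controls the set $E>1/2L$ and the integral of $LE$. For
the set $|P|>1/2L$, average $1-\cos Pr$ over $r\in d\N$ with $r\le8L$. This
average is bounded below on that set, and we apply the first equation in
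\eqref{eq:AB}. For the integral of $L^2P^2$, apply the same equation at one
$r\in[L/2,2L]$.

By \eqref{eq:tail} and Lemma~\ref{lem:sub}, $\int_U|\lambda|\,d\mu<\infty$.
Therefore
\[
 R_U(z)=\int_U\big(1-e^{-Ez_2}\cos Pz_1\big)\,d\mu
\]
is Lipschitz on $\HH$. It equals $R+O(1)$ on $\Lambda$. So \eqref{eq:AB}
extends to all real $r\ge1$:
\begin{equation}\label{eq:three}
 \begin{gathered}
 R_U(ir)=B(r)+O(1)\;,\qquad R_U(r)=\cos\tfrac\pi N\,B(r)+O(1)\;,\\
 R_U(re^{\pi i/4})=c\,\tilde B(r)+O(1)\;.
 \end{gathered}
\end{equation}

\subsection{The light cone}

\begin{lemma}\label{lem:convex}
Let $0<\gamma<1$, and put
$p_\pm=2^{\gamma/2-1}\big(\cos\frac{\pi\gamma}4\pm\sin\frac{\pi\gamma}4\big)$.
For $E\ge0$ the function
\[
 \delta_\gamma(E,P)=\re\,(E+iP)^\gamma-p_+E^\gamma-p_-|P|^\gamma
\]
is non-negative. It vanishes only where $|P|=E$.
\end{lemma}

\begin{proof}
Take $E=1$ and $P=\tan\phi$, with $0\le\phi<\pi/2$. The derivative of
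$\re\,(1+iP)^\gamma$ with respect to the variable $P^\gamma$ is
\[
 (\sin\phi)^{1-\gamma}\,\sin\big((1-\gamma)\phi\big)\;.
\]
This is strictly increasing in $\phi$. At $\phi=\pi/4$ it equals $p_-$, and
$\delta_\gamma(1,1)=0$. By homogeneity and symmetry this proves the claim for
$E>0$. At $\phi=\pi/2$ the same expression equals $\cos\frac{\pi\gamma}2$. Hence
$\cos\frac{\pi\gamma}2>p_-$, which proves the claim for $E=0$.
\end{proof}

\begin{theorem}[\bf Light Cone Bound]\label{thm:upper}
In both frames,
\[
 \limsup_{\gamma\downarrow\alpha}\ (\gamma-\alpha)\int_1^\infty
 \frac{B(r)}{r^{1+\gamma}}\,dr<\infty\;,
 \qquad\text{and}\qquad
 \int_U\delta_\alpha\,d\mu<\infty\;.
\]
\end{theorem}

\begin{proof}
Fix $\gamma_1<1$ larger than $\alpha$ and $\gamma_0$. All estimates below are
uniform in $\gamma\in[\alpha,\gamma_1]$ and $L\ge1$. For $\re\xi\ge0$,
\begin{equation}\label{eq:Mellin}
 \int_0^\infty\frac{1-e^{-r\xi}}{r^{1+\gamma}}\,dr=\Gamma_\gamma\,\xi^\gamma\;,
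 \qquad \Gamma_\gamma=\frac{\Gamma(1-\gamma)}\gamma\;.
\end{equation}
Let $U_L=U\cap\{|\lambda|>1/L\}$. For a unit vector $w\in\HH$, put
$\xi_w=Ew_2-iPw_1$. Then
\begin{equation}\label{eq:trunc}
 \int_1^L\frac{R_U(rw)}{r^{1+\gamma}}\,dr
 =\Gamma_\gamma\int_{U_L}\re\,\xi_w^\gamma\,d\mu
 +O\big(1+B(L)L^{-\gamma}\big)\;.
\end{equation}
Indeed there are three errors. On $U_L$, the range $r<1$ in \eqref{eq:Mellin}
contributes $O(|\lambda|)$, and the range $r>L$ contributes $O(L^{-\gamma})$.
On $U\setminus U_L$, the integral over $1<r<L$ is
$O(L^{-\gamma}(LE+L^2P^2))$. The first error is integrable, and
\eqref{eq:tail} bounds the other two.

For $w=i$, $w=1$ and $w=e^{\pi i/4}$, the function $\re\,\xi_w^\gamma$ equals
\[
 E^\gamma\;,\qquad \cos\tfrac{\pi\gamma}2\,|P|^\gamma\;,
 \qquad\text{and}\qquad 2^{-\gamma/2}\re\,(E+iP)^\gamma\;.
\]
Put $J_L=\int_1^LB(r)r^{-1-\gamma}dr$. Combining \eqref{eq:three} and
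\eqref{eq:trunc}, we obtain
\begin{equation}\label{eq:key}
 2^{-\gamma/2}\,\Gamma_\gamma\int_{U_L}\delta_\gamma\,d\mu
 =c\,\tilde J_L-\kappa(\gamma)J_L+O\big(1+B(L)L^{-\gamma}\big)\;.
\end{equation}
Here
\[
 \kappa(\gamma)=\frac12\Big(\rho+\frac{\cos(\pi/N)}\rho\Big)\;,
 \qquad \rho=\cos\frac{\pi\gamma}4+\sin\frac{\pi\gamma}4\;.
\]
Note that $\kappa(\alpha)=c$. Also $\kappa'>0$ on $(0,1)$, since there
$\rho>1$ and $\rho'>0$.

Add the equations \eqref{eq:key} for the two frames. Write $S=B+\tilde B$ and
$I_L=J_L+\tilde J_L$, and let $D_L\ge0$ be the sum of the two left sides. With a
constant $C_1$ independent of $\gamma$ and $L$,
\begin{equation}\label{eq:sum}
 D_L+(\gamma-\alpha)I_L\le C_1\big(1+S(L)L^{-\gamma}\big)
 =C_1\Big(1+L\,\frac{dI_L}{dL}\Big)\;.
\end{equation}

Let $\gamma_*\le\gamma_0$ be the infimum of the exponents $\gamma'$ with
$S(r)=O(r^{\gamma'})$. Suppose that $\gamma_*>\alpha$, and take $\gamma$ between
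$\frac12(\alpha+\gamma_*)$ and $\gamma_*$. As $S$ is increasing, $I_L\to\infty$.
So for large $L$, inequality \eqref{eq:sum} gives $L\,dI_L/dL\ge\eta I_L$, with
$\eta=(\gamma_*-\alpha)/4C_1$. Thus $I_L$ grows at least like $L^\eta$. But
$I_L\le L^{\gamma_*-\gamma+o(1)}$, which is a contradiction if
$\gamma_*-\gamma<\eta$.

Therefore $\gamma_*\le\alpha$. For $\gamma>\alpha$, let $L\to\infty$ in
\eqref{eq:sum} to obtain $D_\infty+(\gamma-\alpha)I_\infty\le C_1$. This is the
first assertion. The second follows from Fatou's lemma as
$\gamma\downarrow\alpha$.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

So far we have used the correlations only at large distances, and nothing
excludes exponential decay. The additional input is that the phase in
\eqref{eq:cg} is exact down to $m=1$. In this section we work in the diagonal
frame, where sites and faces alternate along the mirror.

\begin{lemma}\label{lem:contact}
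We have $c_0>0$. For every $m\ge1$, we have $c_m=-e^{-\pi i/N}g_m$ with $g_m$
real.
\end{lemma}

\begin{proof}
Let $a_m=(m+\frac12)d$. Then
\[
 T_{md}\Phi(d)=\Psi_{(md,\,a_m)}-\Psi_{((m+1)d,\,a_m)}\;.
\]
These corners lie on the mirror, so $H$ is real on any pair of them, by
Lemma~\ref{lem:H}. Let $m\ge1$, and take $e=(x,a_m)$ and $e'=(x',a_0)$. Then
$x>a_0$ and $x'<a_m$, even when $x=x'$. So the phase in \eqref{eq:inner} is
$e^{-\pi i/N}$ for all four pairs. For $m=0$ there is no twist, and
\eqref{eq:inner} gives
\[
 c_0=2-2\cos\tfrac\pi N\lra{\sigma_d\overline{\sigma_0}}>0\;.\qedhere
\]
\end{proof}

\begin{remark}
Up to a phase, a corner $(x,a)$ on the mirror acts by multiplying by $\sigma_x$
and shifting all the spins to the left of $a$. These are the generators of the
parafermion algebra \cite{FK80,JL17}. The adjoint makes the sequence $c_m$
positive definite. The phase $e^{-\pi i/N}$ is the square root of the
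commutation phase that occurs in the twisted tensor product of \cite{JL17}.
\end{remark}

\begin{theorem}[\bf Exact Growth]\label{thm:lower}
In the diagonal frame, $B(r)\sim Cr^\alpha$ with $0<C<\infty$.
\end{theorem}

\begin{proof}
The sequence $c_m$ is positive definite and summable. Hence
\[
 h(w)=c_0+2\sum_{m\ge1}c_mw^m
\]
has non-negative real part in the closed unit disc. By \eqref{eq:spec},
\eqref{eq:AB} and Lemma~\ref{lem:sub}, $V(m)=2R(md)=o(m)$. So \eqref{eq:V} gives
$\re h(1)=0$. Define
\[
 f(w)=\sum_{m\ge1}g_m(1-w^m)\;,
 \qquad\text{so that}\qquad h(w)-h(1)=2e^{-\pi i/N}f(w)\;.
\]
The harmonic function $\re\,(e^{-\pi i/N}f)$ is non-negative, and it equals
$c_0/2$ at the origin. So it is positive in the open disc. Since $f$ has real
coefficients, the same holds for $\re\,(e^{\pi i/N}f)$. We infer that
\[
 |\arg f(w)|<\frac\pi2-\frac\pi N=(1-\alpha)\,\frac\pi2\;,\qquad |w|<1\;.
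\]
Thus $F=f^{-1/(1-\alpha)}$ is holomorphic with positive real part. By the
Herglotz representation, $(1-w)F(w)$ has a finite, non-negative limit as
$w\uparrow1$. This limit is twice the mass of the representing measure at $1$.
Consequently
\[
 M=\lim_{w\uparrow1}\ (1-w)^{\alpha-1}f(w)
\]
exists in $(0,\infty]$.

Now $f(w)=(1-w)\sum_{m\ge0}w^m\sum_{j>m}g_j$. By \eqref{eq:cg} and $\beta=0$,
the inner sum equals $b((m+1)d)-b(md)$ for large $m$. Summing by parts,
\[
 \lim_{w\uparrow1}\ (1-w)^{1+\alpha}\sum_{m\ge1}B(md)\,w^m=M\;.
\]
Concavity gives $(1-w)\sum_mB(md)w^m=O\big(B(1/(1-w))\big)$. So $M=\infty$ would
imply $B(r)r^{-\alpha}\to\infty$, which contradicts Theorem~\ref{thm:upper}.
Hence $M$ is finite. As $B$ is monotone, Karamata's Tauberian theorem
\cite[XIII.5]{Fel71} gives $B(md)\sim Mm^\alpha/\Gamma(1+\alpha)$.
\end{proof}

\section{Conformal Covariance}\label{sec:conformal}

\subsection{The chiral spectrum}
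Let $\mu_L$ be the image of $L^{-\alpha}\mu|_U$ under
$\lambda\mapsto L\lambda$. Let $\nu$ be the measure
$C\,\Gamma_\alpha^{-1}E^{-1-\alpha}\,dE$ on the ray $P=E>0$, with the constant
$C$ of Theorem~\ref{thm:lower}.

\begin{proposition}\label{prop:chiral}
In both frames, $\int F\,d\mu_L\to\int F\,d\nu$ as $L\to\infty$, for every
continuous function $F$ on $\{E\ge0\}$ with $F=O(\min(|\lambda|,1))$.
\end{proposition}

\begin{proof}
Take a frame in which $B(r)\sim Cr^\alpha$. By \eqref{eq:tail},
\begin{equation}\label{eq:tight}
 \mu_L(|\lambda|>\varepsilon)=O(\varepsilon^{-\alpha})\;,
\end{equation}
uniformly in $\varepsilon>0$ and $L\ge1$. So every sequence $L\to\infty$ has a
subsequence along which $\mu_L$ converges vaguely, away from the origin, to a
measure $\nu'$. The bound \eqref{eq:tight} also gives convergence of the
integrals of $F$.

The function $\delta_\alpha$ is homogeneous of degree $\alpha$. So its
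$\mu_L$-integral over a compact set avoiding the origin equals its
$\mu$-integral over a set that shrinks to the origin. This tends to zero, by
Theorem~\ref{thm:upper}. By Lemma~\ref{lem:convex}, the measure $\nu'$ lives on
$|P|=E$.

We know that $1-\chi(z)$ is integrable. As in the proof of
Proposition~\ref{prop:spec}, the function $k(z)-\int(1-\chi(z))\,d\mu$ is affine
for large $z$. Both terms are $o(r)$ along the real and imaginary axes, so it
is constant. Along the subsequence we obtain
\begin{equation}\label{eq:klimit}
 L^{-\alpha}k(z_L)\to\int\big(1-e^{-Ez_2+iPz_1}\big)\,d\nu'
 \qquad\text{if } z_L/L\to z\in\HH\setminus\{0\}\;.
\end{equation}
For $z=r>0$, equation \eqref{eq:rays} therefore gives
\[
 \int(1-e^{iPr})\,d\nu'=C\,e^{-\pi i\alpha/2}\,r^\alpha\;.
\]
The measure $\nu$ satisfies the same equation, by \eqref{eq:Mellin}. Uniqueness
in the L\'evy--Khintchine formula shows that $\nu'$ and $\nu$ have the same
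$P$-marginal. Both live on $|P|=E$, so $\nu'=\nu$.

By Theorem~\ref{thm:lower} this argument applies in the diagonal frame. There
the right side of \eqref{eq:klimit} is $C(-iz)^\alpha$. Taking $z=e^{\pi i/4}$
in \eqref{eq:rays} shows that $\tilde B(r)\sim Cr^\alpha$. So the argument
applies in the axial frame as well.
\end{proof}

\subsection{Pointwise asymptotics}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a frame. Let $z\in\Lambda$ satisfy $z_2\ge|z|/20$, and let
$L=|z|\to\infty$. By \eqref{eq:second} and \eqref{eq:spec},
\[
 -\Delta_t^2k(z)=\int(1-\chi(t))^2\,\chi(z)\,d\mu\;.
\]
Since $|\chi(z)|=\chi(t)^{z_2/d}$, the integrand is uniformly $O(L^{-2})$. So
the complement of $U$ contributes $O(L^{-2})$. The integral over $U$ is
\[
 L^{\alpha-2}\int L^2\big(1-e^{-dE/L}\big)^2\,e^{(-Ez_2+iPz_1)/L}\,d\mu_L\;.
\]
This integrand is at most $d^2E^2e^{-E/20}$ in modulus. Along a sequence with
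$z/L$ convergent, it converges locally uniformly. By \eqref{eq:tight} and
Proposition~\ref{prop:chiral}, uniformly in the sector,
\[
 -\Delta_t^2k(z)=\big(C\alpha(1-\alpha)+o(1)\big)\,d^2\,(-iz)^{\alpha-2}\;.
\]

Return to the original coordinates, and put $Q(z)=K(z)-Cz^\alpha$. Using both
frames and their quarter turns, we have shown that
\begin{equation}\label{eq:Q}
 \Delta_w^2Q(z)=o\big(|z|^{\alpha-2}\big)
 \qquad\text{where } |\re\,(z\bar w)|\ge|z|/10\;,
\end{equation}
for each $w\in\{1,\,i,\,1+i,\,1-i\}$. The excluded sectors for different $w$
are disjoint. So near any large $z$, estimate \eqref{eq:Q} holds for at least
three of these vectors.

Let $X$ and $Y$ be the shifts by $1$ and $i$. Up to shifts, the four operators
$\Delta_w^2$ are $(X-1)^2$, $(Y-1)^2$, and
\begin{align*}
 (XY-1)^2&=Y^2(X-1)^2+2Y(X-1)(Y-1)+(Y-1)^2\;,\\
 (X-Y)^2&=(X-1)^2-2(X-1)(Y-1)+(Y-1)^2\;.
\end{align*}
Any three of them generate the ideal $(X-1,Y-1)^2$ in the ring of Laurent
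polynomials. This is clear if the first two are among them. Otherwise we may
assume by symmetry that the first is missing. Eliminating the mixed term then
shows that the ideal they generate contains $Y(1+Y)(X-1)^2$. But $Y(1+Y)$ is
invertible modulo $(Y-1)^2$, so this ideal contains $(X-1)^2$.

Hence all second differences of $Q$ are $o(|z|^{\alpha-2})$, uniformly in the
direction. By \eqref{eq:GK},
\[
 G([z,z+u],[0,v])=-\Delta_u\Delta_{-v}K(z)
 =C\alpha(\alpha-1)\,uv\,z^{\alpha-2}+o\big(|z|^{\alpha-2}\big)\;.
\]
This is the theorem, with $A=C\alpha(1-\alpha)$.
\end{proof}

\subsection{Consequences}

\begin{corollary}[\bf Cauchy--Riemann Equations]\label{cor:CR}
In the axial frame, as $z_2\to\infty$,
\[
 \|\Delta_1\Phi(z)\|^2\sim A\,(2z_2)^{-2+2/N}\;,
 \qquad\text{and}\qquad
 \frac{\|\Delta_i\Phi(z)-i\Delta_1\Phi(z)\|}{\|\Delta_1\Phi(z)\|}\to0\;.
\]
\end{corollary}

\begin{proof}
By \eqref{eq:innerG} and Theorem~\ref{thm:main}, for $u,v\in\{1,i\}$,
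\[
 \lra{\Delta_v\Phi(z),\Delta_u\Phi(z)}=(A+o(1))\,u\bar v\,(2z_2)^{\alpha-2}\;.
\]
Expand the two norms.
\end{proof}

\begin{corollary}[\bf Criticality]\label{cor:spin}
There is $A'>0$ such that
$\lra{\sigma_z\overline{\sigma_0}}\ge A'|z|^{-2+2/N}$ for all $z\ne0$. In
particular the correlation length and the susceptibility are infinite.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:H}, $|G([z,z+1],[0,1])|$ is at most the sum of the four spin
correlations between the endpoints of these edges. In the sum over flows, one
moves a source by one step by changing the flow on one edge. This alters each
weight by a bounded factor, as all Fourier coefficients of $W$ are positive.
So the four correlations are positive and comparable to
$\lra{\sigma_z\overline{\sigma_0}}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\section*{Appendix A. The Weights Are Ferromagnetic}

\begin{proof}[Proof of Proposition~\ref{prop:ferro}]
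Insert the series $\log(2\sin\frac x2)=-\sum_{m\ge1}\frac{\cos mx}m$, valid for
$0<x<2\pi$, into \eqref{eq:W}. This gives
\[
 \log\frac{W(n+1)}{W(n)}
 =-\sum_{m\ge1}\frac2m\,\sin\frac{\pi m(2n+1)}N\,\sin\frac{\pi m}{2N}\;.
\]
The terms with $N\mid m$ vanish. Summing over $n$, we obtain
\[
 \log W(n)=\mathrm{const}+\sum_{N\nmid m}
 \frac{\cos(2\pi mn/N)}{2m\cos(\pi m/2N)}\;.
\]
For $0<l<N$, collect the terms with $m\equiv\pm l \pmod{2N}$. Then
\[
 \log W(n)=\mathrm{const}+\sum_{l=1}^{N-1}J_l\cos\frac{2\pi ln}N\;,
\]
where
\[
 J_l=\frac1{2\cos(\pi l/2N)}\sum_{j\ge0}(-1)^j
 \Big(\frac1{2jN+l}-\frac1{2(j+1)N-l}\Big)\;.
\]
The differences in parentheses are positive and strictly decreasing in $j$. So
$J_l>0$. Expanding the exponential shows that all Fourier coefficients of $W$
are positive.

Ginibre's inequality \cite{Gin70} applies to a spin system on a compact abelian
group whose interaction is a positive combination of real parts of characters.
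It says that the expectation of the real part of any character increases with
the couplings. So these expectations increase with the subgraph, and their
limits do not depend on the exhaustion. The imaginary parts have zero
expectation, by the symmetry $s\mapsto-s$. Characters span the local functions,
which completes the proof.
\end{proof}

\begin{thebibliography}{MCALF14}

\bibitem[Alb92]{Alb92}
G.~Albertini, \emph{Bethe-ansatz type equations for the Fateev--Zamolodchikov
spin model}, J. Phys. A \textbf{25} (1992), 1799--1813.

\bibitem[Alc87]{Alc87}
F.~C. Alcaraz, \emph{The critical behaviour of self-dual $Z(N)$ spin systems:
finite-size scaling and conformal invariance}, J. Phys. A \textbf{20} (1987),
2511--2526.

\bibitem[DKLM26]{DKLM26}
H.~Duminil-Copin, K.~K. Kozlowski, P.~Lammers, and I.~Manolescu,
\emph{Gaussian free field convergence of the six-vertex model with
$-1\le\Delta\le-\frac12$}, preprint, 2026.

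\bibitem[DS12]{DS12}
H.~Duminil-Copin and S.~Smirnov, \emph{Conformal invariance of lattice models},
Clay Math. Proc. \textbf{15} (2012), 213--276.

\bibitem[DST17]{DST17}
H.~Duminil-Copin, V.~Sidoravicius, and V.~Tassion, \emph{Continuity of the
phase transition for planar random-cluster and Potts models with $1\le q\le4$},
Commun. Math. Phys. \textbf{349} (2017), 47--107.

\bibitem[Fel71]{Fel71}
W.~Feller, \emph{An introduction to probability theory and its applications},
vol.~II, second ed., Wiley, 1971.

\bibitem[FILS78]{FILS78}
J.~Fr\"ohlich, R.~Israel, E.~H. Lieb, and B.~Simon, \emph{Phase transitions and
reflection positivity. I}, Commun. Math. Phys. \textbf{62} (1978), 1--34.

\bibitem[FK80]{FK80}
E.~Fradkin and L.~P. Kadanoff, \emph{Disorder variables and para-fermions in
two-dimensional statistical mechanics}, Nucl. Phys. B \textbf{170} (1980),
1--15.

\bibitem[FZ82]{FZ82}
V.~A. Fateev and A.~B. Zamolodchikov, \emph{Self-dual solutions of the
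star-triangle relations in $Z_N$-models}, Phys. Lett. A \textbf{92} (1982),
37--39.

\bibitem[Gin70]{Gin70}
J.~Ginibre, \emph{General formulation of Griffiths' inequalities}, Commun.
Math. Phys. \textbf{16} (1970), 310--328.

\bibitem[HS13]{HS13}
C.~Hongler and S.~Smirnov, \emph{The energy density in the planar Ising model},
Acta Math. \textbf{211} (2013), 191--225.

\bibitem[JJ17]{JJ17}
A.~Jaffe and B.~Janssens, \emph{Reflection positive doubles}, J. Funct. Anal.
\textbf{272} (2017), 3506--3557.

\bibitem[JL17]{JL17}
A.~Jaffe and Z.~Liu, \emph{Planar para algebras, reflection positivity},
Commun. Math. Phys. \textbf{352} (2017), 95--133, arXiv:1602.02662.

\bibitem[JMO86]{JMO86}
M.~Jimbo, T.~Miwa, and M.~Okado, \emph{Solvable lattice models with broken
$\Z_N$ symmetry and Hecke's indefinite modular forms}, Nucl. Phys. B
\textbf{275} (1986), 517--545.

\bibitem[JP15]{JP15}
A.~Jaffe and F.~L. Pedrocchi, \emph{Reflection positivity for parafermions},
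Commun. Math. Phys. \textbf{337} (2015), 455--472.

\bibitem[MCALF14]{MCALF14}
R.~S.~K. Mong, D.~J. Clarke, J.~Alicea, N.~H. Lindner, and P.~Fendley,
\emph{Parafermionic conformal field theory on the lattice}, J. Phys. A
\textbf{47} (2014), 452001.

\bibitem[MM77]{MM77}
A.~Messager and S.~Miracle-Sol\'e, \emph{Correlation functions and boundary
conditions in the Ising ferromagnet}, J. Stat. Phys. \textbf{17} (1977),
245--262.

\bibitem[RC07]{RC07}
M.~A. Rajabpour and J.~Cardy, \emph{Discretely holomorphic parafermions in
lattice $Z_N$ models}, J. Phys. A \textbf{40} (2007), 14703--14713.

\bibitem[Smi10]{Smi10}
S.~Smirnov, \emph{Conformal invariance in random cluster models. I. Holomorphic
fermions in the Ising model}, Ann. of Math. \textbf{172} (2010), 1435--1467.

\bibitem[Zam86]{Zam86}
A.~B. Zamolodchikov, \emph{Irreversibility of the flux of the renormalization
group in a 2D field theory}, JETP Lett. \textbf{43} (1986), 730--732.

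\bibitem[ZF85]{ZF85}
A.~B. Zamolodchikov and V.~A. Fateev, \emph{Nonlocal (parafermion) currents in
two-dimensional conformal quantum field theory and self-dual critical points in
$Z_N$-symmetric statistical systems}, Sov. Phys. JETP \textbf{62} (1985),
215--225.

\end{thebibliography}
\end{document}
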